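\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\IH}{I\!H}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newenvironment{proof}{\noindent{\bf Proof:}\ }{\hfill$\square$\medskip}
\begin{document}
\title{A Projective Surface of Degree Eight\\ has at most 171 Nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Call a surface in complex projective space $\PP_3$ {\em nodal} if all its
singularities are ordinary double points ({\em nodes}), and write $\mu(d)$
for the largest number of nodes on a nodal surface of degree $d$. The aim of
this note is to prove that $\mu(8)\leq 171$. The numbers $\mu(d)$ are known
for $d\leq 6$ (\cite{beauville}, \cite{barth}, \cite{jr}; see
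\cite{catanese} for a recent account). In degree eight the published upper
bounds are those of Varchenko (\cite{varchenko}, $\mu(8)\leq 180$) and Miyaoka
(\cite{miyaoka}, $\mu(8)\leq 174$). Together with the octic of Endra\ss\
\cite{endrass} our result gives
\[
    168\leq\mu(8)\leq 171.
\]

The proof studies the double solid branched along an octic $X$. Its plane
sections define a variation of Hodge structure $V$ over the dual projective
space. The Hodge--Riemann relations for $V\otimes V$ show that $X$ has at most
$172$ nodes. If there are exactly $172$, we apply the same relations once
more, on the planes through a node. The resulting inequality is weakened by
the {\em tropes} through that node, the planes which touch $X$ along a
quartic curve. A count of nodes and tropes then gives a contradiction. The
few numerical estimates can be checked by hand.

We rely on Saito's theory of polarizable Hodge modules \cite{saito}, on
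Brylinski's Radon transform \cite{brylinski} and on Clemens' description of
nodal double solids \cite{clemens}. The vectors attached to the nodes below
are a real analogue of Beauville's binary code \cite{beauville}. Cycles with
local coefficients are familiar from \cite{fm}, and an index inequality with
local coefficients serves a different purpose in \cite{co}. The tropes give
equiangular lines, to which we apply the trace argument of \cite{ls}.

The exact value of $\mu(8)$ is not determined here. For $171$ nodes our
inequalities give no contradiction. They do show that the resolved double
solid would have $h^{2,1}=0$.

\section*{The Double Solid}
Let $X=\{F=0\}$ be a nodal octic with $\mu$ nodes. Cohomology is taken with
real coefficients. Blowing up the nodes of the double solid $w^2=F$ gives a
smooth threefold $Y$, with an exceptional quadric $Q_p$ for every node $p$.
Let $H$ be the pull back of a plane, let $D$ be the anti-invariant part of
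$H^2(Y)$ under the covering involution and put $\delta=\dim D$. By
\cite{clemens} we have $h^{2,0}(Y)=0$, $h^{3,0}(Y)=1$ and
\begin{equation}\label{betti}
    b:=b_3(Y)=300-2\mu+2\delta .
\end{equation}
By the theorems of Lefschetz and Hodge, $(v,v')=-vv'H$ is a scalar product on
$D$. After ordering the rulings of $Q_p$, a class $v\in D$ has a bidegree
$\left(\frac12c_p(v),-\frac12c_p(v)\right)$ on $Q_p$. Thus
$v^2Q_p=-\frac12c_p(v)^2$. Define $v_p\in D$ and $x_p\in\QQ$ by
\[
    (v,v_p)=c_p(v),\qquad x_p=|v_p|^2 .
\]
The ramification divisor has class $4H-\sum Q_p$, and $v$ restricts to zero on
it. Hence
\begin{equation}\label{frame}
    \sum_pc_p(v)^2=8|v|^2,\qquad\sum_px_p=8\delta .
\end{equation}
A plane is a {\em trope} if the restriction of $F$ to it is a square. Let
$k_p$ be the number of tropes through the node $p$.

\begin{lemma}\label{tropes}
(a) A trope $\Pi$ contains $28$ nodes. It defines a class $L\in D$ with
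$c_p(L)=\pm1$ at these nodes and $c_p(L)=0$ at all others. We have
$|L|^2=7/2$ and
\[
    \sum_{p\in\Pi}c_p(v)^2=|v|^2+2(v,L)^2,\qquad\sum_{p\in\Pi}x_p=\delta+7 .
\]
(b) Two tropes have exactly four common nodes $p$, and
$(L,L')=\frac12c_p(L)c_p(L')$ for each of them. Every node has $k_p\leq10$.

\noindent
(c) The vectors $v_q$ with $q$ outside a plane $\Pi$ span $L^\perp$ if $\Pi$
is a trope. Otherwise they span $D$.
\end{lemma}
\begin{proof}
(a) Write $\Pi=\{\ell=0\}$ and $F=G^2-\ell R$. The singular points of $X$ on
$\Pi$ are given by $G=R=0$. As they are nodes, these two curves meet
transversally, in $28$ points. The strict transform of $\Pi$ splits into two
copies $\Pi_\pm$ of the plane blown up in these points, and they cut opposite
rulings on $Q_p$. Put $L=\frac12(\Pi_+-\Pi_-)$. On $\Pi_+$ the class $v$ has
degree $-(v,L)$ on a general line and degree $\pm\frac12c_p(v)$ on the
exceptional curves. Therefore
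\[
    2(v,L)^2-\tfrac12\sum_{p\in\Pi}c_p(v)^2=2v^2\Pi_+
    =v^2\Big(H-\sum_{p\in\Pi}Q_p\Big)=-|v|^2+\tfrac12\sum_{p\in\Pi}c_p(v)^2 .
\]
This is the first formula, and the second one is its trace.

(b) A point of $X$ on two tropes is a node, and both planes touch its tangent
cone. So their common line does not lie on this cone, nor on a third trope,
and it meets $X$ in four distinct nodes. On a general double plane one sees
that $(L,L')=\pm\frac12$. By (\ref{frame}) the four products $c_p(L)c_p(L')$
are then equal to $2(L,L')$. On a trope through $p$, the other tropes through
$p$ cut out disjoint triples of the remaining $27$ nodes. So $k_p\leq10$.

(c) If $v$ is orthogonal to these $v_q$, then
$\sum_{p\in\Pi}c_p(v)^2=8|v|^2$. For a trope, (a) gives $7|v|^2=2(v,L)^2$, so
$v\in\RR L$. Otherwise the strict transform $S=H-\sum_{p\in\Pi}Q_p$ is
irreducible. Since $vHS=0$, the Hodge index theorem gives
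$0\geq v^2S=3|v|^2$.
\end{proof}

\section*{The Plane Sections}
Let $P$ be the dual projective space, $h$ its hyperplane class and
$P_p\subset P$ the plane of all planes through $p$. As $X$ is of general type,
its Gauss map is birational onto a surface $X^\vee\subset P$, of degree
\[
    d^*=392-2\mu .
\]
The anti-invariant part of $H^2$ of the double cover of a general plane has
dimension $43$. We give it the negative $(\ ,\ )$ of the cup product and
regard it as a Hodge structure of weight zero. The monodromy invariants form
the space $D$. Their orthogonal complement is a polarized variation of Hodge
structure $V$ of rank $r=43-\delta$.

The planes whose section with $X$ is nonreduced or has a point of multiplicity
$\geq3$ form a finite set $B\subset P$. Indeed the Gauss map contracts a curve
in the first case, and its differential vanishes in the second. Let
$\Pi\notin B$ and consider a singular point of $X\cap\Pi$. Take affine
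coordinates $s,t,\ell$ centred there, with $\Pi=\{\ell=0\}$ and
$F_{ss}(0)\neq0=F_{st}(0)$. Write the nearby planes as $\ell=a_0+a_1t+a_2s$.
After changing $s$ by the Morse lemma, the double planes have local equations
\[
    w^2-s^2=\hbox{unit}\cdot g\quad\hbox{or}\quad
    w^2-s^2=\hbox{unit}\cdot(t-t_0)\,g,\qquad g=\psi(t,a_2)-a_0-a_1t,
\]
according as the point is smooth on $X$ or is a node $p$. In the second case
the two factors are the two branches of the discriminant with respect to $s$.
Here $\psi(0,a_2)=0$, and $t_0$ is a holomorphic function of the plane which
vanishes on $P_p=\{a_0=0\}$.

The small roots $t_1,\ldots,t_n$ of $g$ are functions on a finite cover of a
neighbourhood of $\Pi$. Attach orthonormal symbols $e_i$ to the $t_i$. The
vanishing cycles are the differences $e_i-e_j$, and the local monodromy
permutes $e_1,\ldots,e_n$. For $i,j\geq1$ the cycle $e_i-e_j$ vanishes along
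$X^\vee$ and lies in $V$. At a node the spheres $e_i-e_0$ generate the second
homology of the link in the double solid. We orient them so that
$(v,e_i-e_0)=c_p(v)$ for $v\in D$.

At a general point of $P_p$ we have $n=1$ and no monodromy. So $V$ is defined
on $P\setminus X^\vee$, and its monodromy group is generated by conjugate
reflections. Having no invariants, $V$ is absolutely irreducible. Over $P_p$
number the roots so that $t_1=0$. Then $\nu_p=e_1-e_0-v_p$ is a flat Hodge
section of $V|P_p$, and
\[
    |\nu_p|^2=2-x_p,\qquad(\nu_p,\nu_q)=-(v_p,v_q)\quad\hbox{on }P_p\cap P_q
    \quad(p\neq q).
\]
We have $n\geq2$ along the conic $C_p\subset P_p$ of planes touching the
tangent cone. There $(\nu_p,e_1-e_2)=1$, so $\nu_p\neq0$ and $x_p<2$.

Write $\overline W$ for the direct image sheaf of a local system $W$ given on
a dense open set. For $W=V$ and $W=V\otimes V$ the intersection complex equals
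$\overline W$ outside $B$. Indeed, locally $W$ is a summand of a sum of direct
images of constant sheaves from finite covers, obtained by choosing at most
two distinct roots. These covers are smooth, as their equations can be solved
for coordinates on $P$. Hence $\IH^i(P,W)=H^i(P\setminus B,\overline W)$ for
$i\leq2$. So we can form cup products, and a section $\alpha$ of $\overline W$
along a dense open part of a prime divisor $S$ defines a class
$[S]\alpha\in\IH^2(P,W)$.

A real class of type $(1,1)$ in $\IH^2$ is called a {\em Hodge class}. For
$\gamma,\gamma'\in\IH^2(P,W)$ let $\gamma\gamma'$ be the degree of their
contracted cup product. Every $\gamma$ has a decomposition $hE+\gamma_0$,
where $E$ is a flat section of $W$ and $\gamma_0$ is primitive. For a Hodge
class the Hodge--Riemann relations (\cite{saito}, 5.3.1) say that
\begin{equation}\label{hr}
    \gamma^2\leq(E,E),\qquad\hbox{with equality only if }\gamma_0=0 .
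\end{equation}
The same holds on the plane $P_p$. There a class in $\IH^2$ is determined by
its restriction to the complement of any finite set.

\begin{lemma}\label{restrict}
Let $W=V$ or $V\otimes V$. The restriction of a Hodge class
$\gamma\in\IH^2(P,W)$ to $P_p\setminus B$ extends to a Hodge class
$\gamma|_p\in\IH^2(P_p,W)$, and
\[
    (\gamma|_p)^2=\gamma^2+\sum_{\Pi\in B\cap P_p}N_\Pi(\gamma).
\]
Here $N_\Pi\geq0$ is a quadratic form which depends only on the germ of
$\gamma$ at $\Pi$.
\end{lemma}
\begin{proof}
Let $i$ be the inclusion of $P_p$. Up to shift and twist, $i^*IC(W)$ and
$i^!IC(W)$ are locally the kernel and the cokernel of the logarithm of
monodromy on the unipotent nearby cycles. The image $K$ of the natural map
between them is the primitive part of the middle graded piece. So $K$ is a
Hodge module polarized by the restricted pairing (\cite{saito}, 5.2), and the
image of $\gamma$ in its cohomology has square $\gamma^2$. Outside $B$ the
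complex $i^*IC(W)$ is a sheaf. Its quotient $K$ is therefore the orthogonal
sum of the intersection complex of $W|P_p$ and of summands supported at points
of $B$. The components of $\gamma$ in the latter are primitive Hodge classes
and have square $\leq0$.
\end{proof}

We use three kinds of Hodge classes. If $\pm\alpha$ is the vanishing cycle
along $X^\vee$, put
\[
    Z=\tfrac12[X^\vee]\,\alpha\otimes\alpha\in\IH^2(P,V\otimes V),\qquad
    \zeta_p=[P_p]\,\nu_p\in\IH^2(P,V).
\]
On the local covers they are given by
\begin{equation}\label{local}
    Z=\sum_{1\leq i<j}[t_i=t_j]\,(e_i-e_j)^{\otimes2},\qquad
    \zeta_p=\sum_{i\geq1}[t_i=0]\,(e_i-e_0-v_p),
\end{equation}
where the first sum also runs over the singular points of the plane section.
The decomposition theorem for the universal plane section of $Y$ gives
$\IH^1(P,V)=H^3(Y)$. Choose a basis $\xi_i,\eta_i$ of this space which is
symplectic for the pairing with values in $H^2(P)=\RR h$, and put
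\[
    \omega=\sum_i\left(\xi_i\otimes\eta_i-\eta_i\otimes\xi_i\right)
    \in\IH^2(P,V\otimes V).
\]
We identify $V\otimes V$ with $\operatorname{End}V$. Both $Z$ and $\omega$ are
rational and symmetric.

\begin{lemma}\label{numbers}
(a) $\tr Z=d^*h$, $\tr\omega=bh$, $\omega^2=-b$, $Z\omega=0$ and
$Z^2=d^*+56$.

\noindent
(b) On $P_p$ we have $\omega\nu_p=0$, $(Z\nu_p,\nu_p)=2h$ and
$\zeta_p=h\nu_p-Z\nu_p$.

\noindent
(c) There is a linear map $\zeta\colon D\to\IH^2(P,V)$ with
$\zeta(v_p)=\zeta_p$ for all $p$. It satisfies $\zeta(v)^2=-|v|^2$ and
$(\zeta(v)|_p,\nu_p)=-c_p(v)h$.
\end{lemma}
\begin{proof}
(a) The first three formulas follow from the definitions. The stalks of
$\overline V$ along $X^\vee$ are orthogonal to $\alpha$, so $Z\omega=0$. Let
$\Delta$ be a general plane section of $X^\vee$. On its normalization
$\frac12(Z\alpha,\alpha)$ has degree $Z^2$, and $[X^\vee]=2\sum[t_i=t_j]$ has
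degree $d^{*2}$. On the branch $t_1=t_2$ their difference is
\[
    \sum\left(2-\tfrac12(e_1-e_2,e_i-e_j)^2\right)[t_i=t_j],
\]
in which $[t_1=t_2]$ does not occur. For $n\geq3$ this branch has the form
$a_1\sim t_1^{n-1}$, $a_0\sim t_1^n$, and all other $t_i-t_j$ vanish to first
order on it. So its own roots contribute $3(n-2)+(n-2)(n-3)=n(n-2)$. Every
other branch contributes its full intersection multiplicity. These are exactly
the correction terms in Pl\"ucker's formula for the class of $\Delta$. The dual
of $\Delta$ is the branch curve of a general projection of $X$, of degree $56$.
Hence $d^{*2}-Z^2=d^*(d^*-1)-56$.

(b) The classes $(\xi_i,\nu_p)$ and $(\eta_i,\nu_p)$ lie in
$H^1(P_p\setminus B)=0$. At the node, $a_0$ is a unit times $t_1\cdots t_n$.
On the sheet $t_1=0$ we therefore get from (\ref{local})
\[
    Z\nu_p=\sum_{j\geq2}[t_j=0]\,(e_1-e_j),\qquad
    \zeta_p=[a_0=0]\,\nu_p-Z\nu_p .
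\]
Here $[a_0=0]$ restricts to $h$, and $t_2\cdots t_n$ is a reduced equation of
the conic $C_p$.

(c) We have $(\zeta_q|_p,\nu_p)=-(v_p,v_q)h$. For $q\neq p$ this is clear, and
for $q=p$ it follows from (b). So $\zeta_p\zeta_q=-(v_p,v_q)$. The $v_p$ span
$D$, and by (\ref{hr}) every linear relation between them holds between the
$\zeta_p$.
\end{proof}

\section*{$X$ has at most 172 nodes}
The flat sections of $V\otimes V$ are the multiples of the identity. So
(\ref{hr}), applied to $Z+\theta\omega$, reads
\[
    d^*+56-b\theta^2\leq(d^*+b\theta)^2/r .
\]
For $\theta=-d^*/(r+b)$ this becomes $(d^*+56)(r+b)\leq d^{*2}$. In particular
$d^*>10$. By (\ref{betti}) we have $2(r+b)=d^*+b-6$, thus
\[
    (d^*+56)(d^*+b-6)\leq2d^{*2}.
\]
As $b\geq2$, it follows that $d^{*2}-52d^*+224\geq0$. Hence $d^*\geq48$, which
means $\mu\leq172$. For $d^*=48$ and $d^*=50$ the inequality forces the even
number $b$ to be $2$.

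From now on assume $\mu=172$. Then
\[
    d^*=48,\qquad b=2,\qquad\delta=23,\qquad r=20,
\]
and $H^3(Y)$ has only the types $(3,0)$ and $(0,3)$.

\section*{The Planes through a Node}
Fix a node $p$ and abbreviate
\[
    \nu=\nu_p,\qquad x=x_p,\qquad k=k_p,\qquad z=1/|\nu|^2=1/(2-x).
\]
In this section we bound $x$ for $k\leq5$. Let $V'$ be the orthogonal
complement of $\nu$ in $V|P_p$. It has rank $19$, but it need not be
irreducible. So we first determine its summands.

Write $F=f_2u^6+f_3u^5+\cdots+f_8$ with ternary forms $f_i$ of degree $i$, the
node being $(0:0:0:1)$. Projection from $p$ is a fibration
$\pi\colon Y\to\PP_2$ in curves of genus two. Let $J$ be the local system of
their first cohomology groups. The points of $P_p$ are the lines
$\lambda\subset\PP_2$, and $V'$ is the complement of the monodromy invariants
in the anti-invariant part of $H^2(\pi^{-1}\lambda)$.

Over a general line, a reducible fibre consists of two smooth rational curves
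of self-intersection $-3$. Their difference $\epsilon$ has $|\epsilon|^2=12$.
Let $\Gamma$ run over the irreducible curves in $\PP_2$ along which the fibres
are reducible, and let $m=m_\Gamma$ be the degree of $\Gamma$. The classes
$\pm\epsilon$ define a local system $\chi_\Gamma$ of rank one on an open part
of $\Gamma$. Call $\Gamma$ {\em split} if $\chi_\Gamma$ is trivial. The surface
$\pi^{-1}\lambda$ has Euler number $46$, so its singular fibres contribute
$50$, and each reducible one contributes at least $3$. The split lines
correspond to the $k$ tropes through $p$. {\em We omit them from the curves
$\Gamma$}, so that
\begin{equation}\label{degree}
    \sum m_\Gamma\leq16-k .
\end{equation}
The Leray spectral sequence gives an orthogonal decomposition
$V'=W_J\oplus\bigoplus W_\Gamma$. Here $W_J$ is the non-invariant part of
$H^1(\lambda,\overline J)$, and $W_\Gamma$ is the non-invariant part of the
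span of the $m$ classes $\epsilon$ over $\Gamma\cap\lambda$. The rank of
$W_\Gamma$ is $m-1$ if $\Gamma$ is split and $m$ otherwise. In the
decomposition of $H^3(Y)$ given by $\pi$, only $\IH^2(\PP_2,J)$ can contain the
type $(3,0)$. Hence
\begin{equation}\label{rigid}
    \IH^2(\PP_2,J)=H^3(Y),\qquad\IH^1(\Gamma,\chi_\Gamma)=0 .
\end{equation}

\begin{lemma}\label{blocks}
One of the following two cases occurs.
\begin{itemize}
\item[I.] $J$ is irreducible over $\QQ$. Then call $W_0=W_J$ and the
$W_\Gamma$ the blocks of $V'$.
\item[II.] In suitable coordinates $F$ is even in $u$. The reflection
$\iota\colon(u,w)\mapsto(-u,w)$ splits $W_J$ into an invariant part $W_+$ and
an anti-invariant part $W_0$. Then call $W_0$, $W_+$ and the $W_\Gamma$ the
blocks of $V'$.
\end{itemize}
In both cases every rational symmetric endomorphism of the variation $V'$ is
a scalar on each block.
\end{lemma}
\begin{proof}
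A proper rational subsystem of $J$, or its annihilator, has rank one or two.
It gives a monodromy invariant group of two or four $2$--torsion points on the
Jacobian. The nonzero $2$--torsion points are the pairs of roots of $F$, as a
sextic in $u$. Since $X$ is irreducible, the six roots are permuted
transitively. So the group has order four and consists of zero and three
disjoint pairs. Exchanging the roots in each pair is a birational involution
of $X$. It is linear, because $X$ is a canonical model with $K_X=4H$ and
torsion free Picard group. It preserves all lines through $p$, so we are in
case II. The same argument shows that the two eigenspaces $J_\pm$ of $\iota$
are irreducible over $\QQ$. They are not isomorphic, since $\iota$ changes the
sign of the holomorphic three-form and so
$\IH^2(\PP_2,J_+)=0\neq\IH^2(\PP_2,J_-)$.

The Radon transform is an equivalence between the categories of perverse
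sheaves on $\PP_2$ and on its dual, both taken modulo constant sheaves
\cite{brylinski}. Hence the blocks are pairwise non-isomorphic and irreducible
over $\QQ$, and they have the same endomorphisms as $J$, $J_\pm$ and
$\chi_\Gamma$ respectively. A rational symmetric Hodge endomorphism of a block
generates a totally real field. For $W_\Gamma$ this field is $\QQ$. For the
other blocks it acts on a Hodge structure of odd weight and dimension two,
namely on $\IH^2(\PP_2,J)$ in case I and on a fibre of $J_\pm$ in case II. So
again it is $\QQ$.
\end{proof}

Now consider the class
\[
    \gamma=Z-2h\,\id-2\omega .
\]
By Lemma \ref{numbers} we have $\gamma^2=104-192+88=0$ and $\gamma\omega=0$.
For a sum $W$ of blocks let $\tau_W$ and $\rho_W$ be the degrees of the traces
of $\gamma|_p$ and of $(h\,\id+\omega)|_p$ on $W$. For the blocks $W_0$ and
$W_\Gamma$ we write $\tau_0,\rho_0$ and $\tau_\Gamma,\rho_\Gamma$.

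\begin{lemma}\label{traces}
(a) We have $\rho_0=\rk W_0+2$, and $\rho_W=\rk W$ for the other blocks.
Moreover $\rho_{V'}=21$ and $\tau_{V'}=6-2z$.

\noindent
(b) If $\Gamma$ is not split, then $\tau_\Gamma=m/6$. If $\Gamma$ is split,
then $\frac{2(m-1)}{3m}\leq\tau_\Gamma\leq\frac m6$.

\noindent
(c) In case II the curve $M=\{f_8=0\}$ is nodal, with an odd number
$\mu_0\geq15$ of nodes. The $\iota$--invariant part $V'_+$ of $V'$ has rank
$\rho_+=(\mu_0-7)/2$ and $\tau_{V'_+}=3$. Every $\Gamma$ is either a component
of $M$, with $W_\Gamma\perp V'_+$, or the conic $\{f_2=0\}$, with
$W_\Gamma\subset V'_+$. Finally $\rk W_+\geq3$.
\end{lemma}
\begin{proof}
(a) We compute on a general line $\Lambda\subset P_p$. Let $\phi$ be the local
monodromy at a point of $\Lambda\cap X^\vee$. At a smooth point of $X$ the
function $a_0$ is a coordinate on $\Lambda$. So the $n$ roots are permuted
cyclically, and each $[t_i=t_j]$ has degree $1/n$. Now
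$\frac1n\sum_{i<j}(e_i-e_j)^{\otimes2}$ is the orthogonal projection onto the
span of the $e_i-e_j$. At the two points of $\Lambda\cap C_p$ the same applies
to the roots $t_2,\ldots,t_n$ at $p$. So the local contribution of $Z$ is the
projection onto the image of $\phi-1$, except for an extra term
$\frac1{n-1}\sum_{j\geq2}(e_j-e_1)^{\otimes2}$ at these two points. Thus
\begin{equation}\label{trace}
    \deg\tr_WZ=\sum_\phi\rk(\phi-1|W)+2\,|(e_2-e_1)_W|^2,
\end{equation}
where the index $W$ denotes the orthogonal projection. For $W\subset V'$ the
sum over $\phi$ equals $2\rk W+h^1(\Lambda,\overline W)$, by the formula for
the Euler characteristic.

Taking $W=V$ in (\ref{trace}) gives $\sum\rk(\phi-1)=44$, so
$h^1(\Lambda,\overline{V'})=6$. The base curve $C$ of the pencil $\Lambda$ is
a general fibre of $\pi$. The group $H^1(\Lambda,\overline{V'})$ is a summand
of the third cohomology of the blow-up of $Y$ along $C$. Comparing dimensions
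we find
\begin{equation}\label{pencil}
    H^1(\Lambda,\overline{V'})=H^3(Y)\oplus H^1(C).
\end{equation}
By (\ref{rigid}) we have
$H^1(\Lambda,\overline{W_\Gamma})=\IH^1(\Gamma,\chi_\Gamma)=0$, and in case II
the space $H^3(Y)$ is anti-invariant under $\iota$. So $H^3(Y)$ lies in
$H^1(\Lambda,\overline{W_0})$. The trace of $\omega$ therefore has degree $2$
on $W_0$ and degree $0$ on the other blocks. As
$|(e_2-e_1)_{V'}|^2=2-z$, this proves (a).

(b) Put $\sigma=2e_2-e_1-e_0$, a class in $H^2(\pi^{-1}\lambda)$ for $\lambda$
near $C_p$. By (\ref{trace}) we have
$\tau_\Gamma=\frac12|\sigma_{W_\Gamma}|^2$. We claim that
$(\sigma,\epsilon)=\pm2$ for every reducible fibre.

Let $A$ be a component of this fibre. By simultaneous resolution its class
specializes to $A_0+R$ on the minimal resolution of the limiting double plane.
Here $A_0$ maps isomorphically onto a line, so $A_0^2=-3$, and $R$ lies in the
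lattice of the exceptional curves. Being the strict transform of a smooth
curve, $A_0$ meets each exceptional chain at most once. The fundamental
weights of a root system of type $A$ are shortest in their classes modulo the
root lattice. Hence $(A_0+R')^2\leq-3$ for all $R'$ in that lattice. In
particular $(A\pm\alpha)^2\leq-3$, so $|A\cdot\alpha|\leq1$, for all roots
$\alpha=e_i-e_j$. The root $e_1-e_0$ is, up to sign, the exceptional curve of
$\pi^{-1}\lambda$, which $A$ meets once. It follows that $A\cdot\sigma=\pm1$,
and this proves the claim.

If $\Gamma$ is not split, we get
$\tau_\Gamma=\frac12\cdot m\cdot\frac4{12}=\frac m6$. If $\Gamma$ is split, the
components of the fibres sweep out two surfaces $S_\pm$. The class
$v=\frac12(S_+-S_-)\in D$ restricts to the invariant vector
$\frac12\sum\epsilon$, and $(\sigma,v)=c_p(v)$. Hence
$\tau_\Gamma=\frac16\left(m-c_p(v)^2/m\right)$. The curve $S_+\cap Q_p$ is
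irreducible, of some bidegree $(i,j)$ with $i+j=m\geq2$. So
$|c_p(v)|=|i-j|\leq m-2$.

(c) The singular points of $M$ are the nodes of $X$ on the plane $u=0$, and
they are nodes of $M$. The other nodes are $p$ and $(171-\mu_0)/2$ pairs. The
nodes of a nodal octic impose independent conditions on forms of degree nine,
and its partial derivatives have no quadratic syzygy (\cite{dimca}; see
\cite{ds}, Theorem 9 and (0.6)). The forms of degree nine which are odd in $u$
form a space of dimension $95$, and those in the Jacobian ideal form a
subspace of dimension $16$. So $1+(171-\mu_0)/2\leq79$, that is $\mu_0\geq15$.

Next we add up the traces of $\iota$ on the images of all $\phi-1$. Singular
points not fixed by $\iota$ contribute nothing. The pencil has $56-2\mu_0$
points of contact on $M$. There $\iota$ is $(s,t,w)\mapsto(s,-t,w)$. It permutes
the $e_i$ without fixed points and has trace $-1$. At $p$ it is
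$(s,t,w)\mapsto(-s,-t,w)$. There it acts as minus a permutation which moves
all of $e_2,\ldots,e_n$, and has trace $+1$. Consequently
\[
    \sum\rk(\phi-1|V'_+)=\tfrac12\left(44-(56-2\mu_0)+2\right)=\mu_0-5 .
\]
By (\ref{pencil}) we have $h^1(\Lambda,\overline{V'_+})=2$, which gives the
rank. The invariant part of $\frac12\sigma$ is $\frac12(e_2-e_j)$ for some
$j>2$. So (\ref{trace}) gives $\tau_{V'_+}=2+1$.

On a reducible fibre $F$ is the square of an odd or of an even polynomial in
$u$. In the first case $f_8=0$ and $\iota$ exchanges the components. In the
second case $f_2=0$ and $\iota$ preserves them. Finally $W_+$ contains the
invariant holomorphic two-form of the double plane and its conjugate. Its
local monodromies are not all trivial, so it also contains combinations of
vanishing cycles, which become algebraic in the limit. Hence $\rk W_+\geq3$.
\end{proof}

\begin{lemma}\label{index}
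Let $\Phi=\sum\tau_W^2/\rho_W$, the sum being taken over all blocks. Then
\begin{equation}\label{main}
    4z^2+\left(4-\tfrac23k\right)z-4\leq\Phi .
\end{equation}
\end{lemma}
\begin{proof}
Let $\zeta'(v)$ be the $V'$--component of $\zeta(v)|_p$. The germ of $\zeta_q$
at a plane $\Pi$ vanishes if $q\notin\Pi$. So by Lemma \ref{tropes}(c) the form
$N_\Pi(\zeta(v))$ vanishes unless $\Pi$ is a trope, and then it is a multiple
of $(v,L)^2$. Let $L_1,\ldots,L_k$ be the classes of the tropes through $p$,
with $c_p(L_i)=1$. Lemmas \ref{restrict} and \ref{numbers}(c) give
\[
    \zeta'(v)^2=-|v|^2-z\,c_p(v)^2+\sum\kappa_i(v,L_i)^2,\qquad\kappa_i\geq0 .
\]
This is $\leq0$ by (\ref{hr}), as $V'$ has no invariants. For
$v=L_i-\frac12v_p$ we have $(v,L_i)=3$ and $|v|^2+z\,c_p(v)^2=3$. So
$\kappa_i\leq1/3$, and
\[
    \zeta'(v_p)^2\leq-x-zx^2+k/3=2-4z+k/3 .
\]

For rational $\theta$ put $\gamma_\theta=\gamma+\theta\omega$, so that
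$\gamma_\theta^2=-2\theta^2$. By Lemma \ref{numbers}(b) we have
$\gamma_\theta\nu=-h\nu-\zeta_p$ and $z(\gamma_\theta\nu,\nu)=(2z-2)h$ on
$P_p$. Let $\gamma'_\theta$ be the component of $\gamma_\theta|_p$ in
$V'\otimes V'$. Then Lemma \ref{restrict} yields
\[
    -2\theta^2\leq(\gamma_\theta|_p)^2
    =(2z-2)^2+2z\,\zeta'(v_p)^2+\gamma_\theta'^{\,2}.
\]
By (\ref{hr}) and Lemma \ref{blocks},
\[
    \gamma_\theta'^{\,2}\leq\frac{(\tau_0+2\theta)^2}{\rho_0-2}
    +\sum_{W\neq W_0}\frac{\tau_W^2}{\rho_W}.
\]
Taking $\theta=-\tau_0/\rho_0$ we obtain
$0\leq(2z-2)^2+2z(2-4z+k/3)+\Phi$.
\end{proof}

\begin{lemma}\label{key}
If $k\leq5$, then $x<0.988+0.014k$.
\end{lemma}
\begin{proof}
Suppose not. As $z=1/(2-x)\geq x$, we then have $z\geq z_k$, where
$z_k=0.988+0.014k$ for $k\leq4$ and $z_5=1.06$. Eliminate $\tau_0$ from $\Phi$
by means of $\tau_{V'}=6-2z$. By (\ref{degree}) and Lemma \ref{traces} we get
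$\tau_0=c-2z$ with $c\geq0$, and $\rho_0\geq3$. So the left side of
(\ref{main}) grows faster with $z$ than the right side, and (\ref{main}) still
holds if we replace $z$ by $z_k$. This contradicts the following table, whose
last two rows we now verify.
\[
\begin{array}{l|cccccc}
    k & 0&1&2&3&4&5\\ \hline
    \hbox{left side of (\ref{main})}> &3.85&3.35&2.83&2.30&1.75&1.20\\
    \Phi\hbox{ in case I}< &3.24&2.67&2.25&1.95&1.71&1.18\\
    \Phi\hbox{ in case II}< &2.96&2.89&2.82&2.13&1.52&1.18
\end{array}
\]

{\em Case I.} Put $\tau=\sum\tau_\Gamma$ and $\rho=\sum\rho_\Gamma$. Since
$\tau_\Gamma/\rho_\Gamma\leq1/3$, we have
\[
    \Phi\leq\frac\tau3+\frac{(6-2z_k-\tau)^2}{21-\rho},\qquad
    0\leq\tau\leq\frac{16-k}6,\qquad0\leq\rho\leq16-k .
\]
This bound is convex in $(\tau,\rho)$. For $k\leq4$ its maximum is
$(6-2z_k)^2/(5+k)$. For $k=5$ we use in addition that
$\tau_\Gamma/\rho_\Gamma\geq2/33$. If $\rho\leq10$, the maximum is then attained
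at $(\tau,\rho)=(20/33,10)$ and is less than $1.18$. If $\rho=11$, no $\Gamma$
is split, so $\tau=11/6$ and $\Phi<1.04$.

{\em Case II.} Write $\Phi=\Phi_++\Phi_-$, where $\Phi_+$ comes from the blocks
in $V'_+$. A conic has $\tau_\Gamma=1/3$, whether it is split or not. So
$\Phi_+$ is one of the numbers
\[
    \frac9{\rho_+},\qquad\frac19+\frac{64}{9(\rho_+-1)},\qquad
    \frac1{18}+\frac{64}{9(\rho_+-2)}.
\]
Here $\rho_+\geq4$, and the last number occurs only for $\rho_+\geq5$. Hence
$\Phi_+\leq67/27$. The tropes through $p$ give $k$ lines in $M$, so
$\mu_0\geq7k-\binom k2$. For $k=3$ we get $\rho_+\geq6$ and $\Phi_+\leq11/6$.
For $k=4$ we get $\rho_+\geq8$ and $\Phi_+\leq67/54$. Let $\tau$ be the sum of
the $\tau_\Gamma$ with $\Gamma\subset M$. Then
\[
    \Phi_-\leq\frac\tau3+\frac{(3-2z_k-\tau)^2}{\rho_0},\qquad
    0\leq\tau\leq\frac{8-k}6 .
\]
With $\rho_0\geq3$ this is less than $0.477$, $0.399$, $0.334$, $0.295$,
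$0.278$ for $k=0,\ldots,4$, as required.

For $k=5$ the curve $M$ consists of five lines and a cubic. As $\mu_0$ is odd,
either the cubic is smooth and $\rho_+=9$, or it has two nodes and
$\rho_+=10$. In both cases $\rho_0\geq21-10-3=8$. By (\ref{rigid}) a smooth
cubic cannot be a split curve $\Gamma$. So in the first case
\[
    \Phi\leq\tfrac{15}{14}+
    \max\left(\tfrac{0.88^2}8,\ \tfrac1{12}+\tfrac{0.38^2}8\right)<1.18 .
\]
In the second case
$\Phi\leq\frac{17}{18}+\frac16+\frac{0.38^2}8<1.14$.
\end{proof}

\section*{$X$ cannot have 172 nodes}
Let $T$ be the number of tropes. By (\ref{frame}) and Lemma \ref{tropes},
\[
    \sum x_p=184,\quad\sum k_px_p=30T,\quad\sum k_p=28T,\quad
    \sum k_p(k_p-1)=4T(T-1).
\]
The mean of the $x_p$ is $\bar x=46/43=1.06976\ldots$, and we obtain
\begin{equation}\label{sums}
\begin{gathered}
    \sum(k_p-6)(x_p-\bar x)=\frac{2T}{43},\qquad\sum(k_p-6)=28T-1032,\\
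    \sum(k_p-6)(k_p-7)=4(T-42)(T-43).
\end{gathered}
\end{equation}
By Lemma \ref{key} a node on few tropes has $x_p<\bar x$. The next lemma gives
the opposite inequality for a node on many tropes. Together they make the
first sum in (\ref{sums}) too large.

\begin{lemma}\label{many}
If $k_p\geq8$, then $x_p-\bar x>0.07$. If $k_p=7$, then $x_p-\bar x>0.007$. If
$k_p=7$ and $T\geq36$, then $x_p-\bar x>0.0199$.
\end{lemma}
\begin{proof}
Let $L_1,\ldots,L_k$ be the classes of the tropes through $p$, with
$c_p(L_i)=1$. By Lemma \ref{tropes} we have $(L_i,L_j)=\frac12$ for $i\neq j$.
So
\[
    v_p=\frac2{k+6}\sum L_i+v',\qquad x_p=\frac{2k}{k+6}+|v'|^2,
\]
with $v'$ orthogonal to all $L_i$. This proves the first two claims.

Let $k=7$ and let $L$ belong to one of the other $T-7$ tropes. Then
$(v_p,L)=0$, whereas $\sum(L_i,L)$ is an odd multiple of $\frac12$. Hence
$|(v',L)|\geq1/13$. Consider the operator $S=\sum L\otimes L$ on $D$, summed
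over all tropes. It has $\tr S=7T/2$ and $\tr S^2=T(T+48)/4$. From
$(\tr S)^2\leq23\tr S^2$ we get $T\leq42$. For $36\leq T\leq42$,
\[
    \tr(S-5)^2=T^2/4-23T+575\leq71 .
\]
So all eigenvalues of $S$ are less than $13.43$, and
$13.43\,|v'|^2\geq(Sv',v')\geq29/169$. Therefore
$x_p-\bar x\geq\frac4{559}+\frac{29}{169\cdot13.43}>0.0199$.
\end{proof}

Now put
\[
    (\alpha,\beta)=\left\{\begin{array}{ll}
        (0.007,\ 0.009)&\hbox{if }T\leq35,\\
        (0.0199,\ 0.0145)&\hbox{if }T\geq36.
    \end{array}\right.
\]
By Lemma \ref{key} we have $x_p-\bar x\leq\alpha+\beta(k_p-7)$ for $k_p\leq5$.
By Lemma \ref{many} the reverse inequality holds for $7\leq k_p\leq10$. So
every node satisfies
\[
    (k_p-6)(x_p-\bar x)\geq\alpha(k_p-6)+\beta(k_p-6)(k_p-7).
\]
Summing over the nodes and using (\ref{sums}) gives
\[
    \alpha(28T-1032)+4\beta(T-42)(T-43)-\frac{2T}{43}\leq0 .
\]
On the integers $T\leq35$ the left side is smallest at $T=35$, where it exceeds
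$0.024$. On the integers $T\geq36$ it is smallest at $T=38$, where it exceeds
$0.029$. This contradiction excludes $\mu=172$. Hence every nodal surface of
degree eight in $\PP_3$ has at most $171$ nodes.

\end{document}
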